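\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}[1]{{\rm e}^{#1}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\caX}{{\mathcal X}}
\newcommand{\bsB}{{\boldsymbol B}}
\newcommand{\bsC}{{\boldsymbol C}}
\newcommand{\sfp}{{\mathsf p}}
\newcommand{\sfk}{{\mathsf k}}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Shape of a condensate emerging in finite time]{The shape of the emerging condensate\\ when condensation occurs in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{quote}
{\small
{\bf Abstract.}
We study kinetic equations for bosons in a heat bath whose rates are scale invariant at low energies. The main example is the Boltzmann--Compton equation for photons with the exact Klein--Nishina kernel. Whenever a solution with bounded occupation numbers blows up at a finite time $T$, we show that a Dirac mass of strictly positive weight appears at the origin at that very time. Under a smoothness and a positivity condition on the kernel, which we verify for Compton scattering at all sufficiently small electron temperatures, the emerging condensate has a universal shape. For photons it is a Gaussian line of relative width of order $|\log(T-t)|^{-1/2}$, located at an explicit multiple of $\sqrt{(T-t)/|\log(T-t)|}$. It leaves behind a power law spectrum with an explicit anomalous exponent.
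}

\vspace{4mm}
\noindent
{\footnotesize {\it Keywords:} Bose--Einstein condensation, kinetic equation, Compton scattering, blow-up profile, soliton, anomalous exponent.}

\vspace{1mm}
\noindent
{\footnotesize {\it 2020 Math.\ Subj.\ Class.:} 35Q20 (primary); 35B44; 45K05; 82C26; 82C40.}
\end{quote}

\section{Motivation and background}

A gas of bosons in equilibrium with a heat bath can hold only a limited number of particles in its excited states. The others collect at the lowest energy and form a condensate. Effective models describe this process by a non-linear equation for the density $p_t(x)$ of particles with energy $x>0$. Following Betz, Dereich and M\"orters \cite{BDM18}, we say that condensation occurs at time $T\le\infty$ if there are $\rho>0$ and $q\in L^1$ with
\begin{equation}\label{cond}
\lim_{t\uparrow T}\int_0^\infty \phi(x)p_t(x)\dd x=\rho\,\phi(0)+\int_0^\infty\phi(x)q(x)\dd x
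\end{equation}
for all bounded continuous $\phi$. Shortly before time $T$, the density then has a high peak of mass $\rho$ near the origin. One would like to know where this emerging condensate sits, what it looks like, and whether its shape depends on the initial condition.

For $T=\infty$ there is a general answer. Escobedo, Mischler and Vel\'azquez \cite{EMV04} found a Gamma density on the scale $1/t$ in a model of photons scattered by electrons, and Dereich and M\"orters \cite{DM13} found the same shape in Kingman's model of selection and mutation. In \cite{BDM18} it is shown to be universal for a class of equations with regular coefficients, which contains heat bath models from \cite{BSP84} and \cite{EM01}.

The case $T<\infty$ is left open in \cite{BDM18}, whose authors knew of no natural model of this kind in which even \eqref{cond} had been established at a finite time. (In a different setting, that of chemotaxis, a finite time collapse to a Dirac mass was constructed in \cite{HV96}.) For the Boltzmann--Nordheim equation, Escobedo and Vel\'azquez \cite{EV15} prove that solutions blow up and that an atom forms in finite time, but they do not obtain a profile. Numerical work suggests that the spectrum at the blow-up time is a power law whose exponent is not fixed by dimensional analysis; see the discussion in \cite{BV15}.

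The photon model is a natural place to look for an example. Its condensation takes infinite time in \cite{EM01,EMV04} because the scattering kernel is taken to be bounded near the origin, whereas the physical kernel is asymptotically homogeneous of degree $-3$ there. For a non-relativistic approximation of this kernel, which is also singular along the axes, the Cauchy problem need not have a solution \cite{FN06}. Cort\'es and Escobedo \cite{CE19} truncate that approximation and construct weak solutions, without deciding whether they develop an atom. Much more is known about the diffusion approximation of the model, the Kompaneets equation. There photons reach the origin in finite time, for instance through a shock wave \cite{ZL69,EHV98,BILLP23}. However, their number is the time integral of a bounded flux \cite{BILLP23}, so that \eqref{cond} never holds with $\rho>0$ at a finite time.

Physicists have long argued that the diffusion approximation fails at the shock, and that the integral equation produces narrow spectral lines, or solitons, instead \cite{ZS72,Z75,TAT15}. Lines with a Gaussian top, whose speed depends logarithmically on the noise level, are known from formal computations for a translation invariant model of plasma turbulence \cite{ZMR75}.

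In this paper we determine the shape of the emerging condensate for a class of equations with scale invariant rates, which includes the photon model with its exact relativistic kernel. We show that \emph{every} blow-up satisfies \eqref{cond} with $\rho>0$, so that the condensate is born with a jump. Under two further conditions on the kernel we show that it emerges as a single Gaussian line, and we compute the position and width of the line and the exponent of the spectrum it leaves behind. We do not assume that the solution converges, or that it is close to a special solution. We do not treat the Boltzmann--Nordheim equation, or the continuation of solutions beyond the blow-up time.

Several tools are borrowed. As in \cite{BDM18}, we treat the equation as a linear one with unknown coefficients. The first a priori estimate adapts Kaplan's method of weighted averages \cite{K63}. The limiting problem with a constraint is of the kind used in adaptive dynamics \cite{DJMP05}, and we solve it by a frequency domain argument in the spirit of Popov's criterion for Volterra equations, see \cite{GLS90}.

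\section{Assumptions and main results}

Fix $\alpha>0$ and think of $x^\alpha$ as the density of states. Let $w(x,y)$ be the rate coefficient for a transition from energy $y$ to energy $x$, both measured in units of the bath temperature. We consider the equation
\begin{equation}\label{main}
\partial_tp_t(x)=\int_0^\infty\Big(w(x,y)p_t(y)\big(x^\alpha+p_t(x)\big)-w(y,x)p_t(x)\big(y^\alpha+p_t(y)\big)\Big)\dd y .
\end{equation}
Put $a(x,y)=w(x,y)-w(y,x)$ and $\ell(x)=\int_0^\infty w(y,x)y^\alpha\dd y$. Then \eqref{main} has the form $\partial_tp_t=\bsB[p_t]p_t+x^\alpha\bsC[p_t]$ of \cite{BDM18}, with
\[
\bsB[p](x)=\int_0^\infty a(x,y)p(y)\dd y-\ell(x),\qquad \bsC[p](x)=\int_0^\infty w(x,y)p(y)\dd y .
\]
We write $\bar x=\min\{x,1\}$ and assume the following throughout.
\begin{itemize}
\item[(A1)] The function $w\colon(0,\infty)^2\to(0,\infty)$ is continuous, satisfies the detailed balance relation $\e{x}w(x,y)=\e{y}w(y,x)$, and $\bar\ell:=\sup\ell<\infty$. For every $N\ge0$ there is $C_N$ with
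\[
w(x,y)\le C_N\,(\bar x/\bar y)^N\,\bar y^{-\alpha-1}\qquad\text{for }x\le y .
\]
\item[(A2)] As $\lambda\downarrow0$, the functions $\lambda^{\alpha+1}w(\lambda x,\lambda y)$ converge locally uniformly on $(0,\infty)^2$ to a strictly positive function $w_0(x,y)$.
\end{itemize}
The limit $w_0$ is symmetric and homogeneous of degree $-\alpha-1$. Hence
\[
k(r):=(1-\e{-r})\,w_0(\e{-r},1),\qquad r\in\bbR,
\]
is positive for $r>0$ and satisfies $k(-r)=-\e{-\alpha r}k(r)$. We define
\begin{equation}\label{constants}
\kappa=\int_0^\infty k(r)\dd r,\qquad \kappa_-=\int_0^\infty \e{-\alpha r}k(r)\dd r,\qquad \gamma=\frac{w_0(1,1)}{\kappa},
\end{equation}
and note that $\int_\bbR k=\kappa-\kappa_->0$. For the shape of the condensate we need two more conditions.
\begin{itemize}
\item[(A3)] For $x\ne y$ in $(0,1]$, the function $w$ is twice continuously differentiable in $x$, and for some constant $C$,
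\[
|(x\partial_x)^jw(x,y)|\le C\,(x/y+y/x)^C\,w(x,y),\qquad j=1,2 .
\]
The convergence in (A2) extends to the first two $x$-derivatives, locally uniformly off the diagonal.
\item[(A4)] For all $\xi>0$ we have $\int_0^\infty k(r)\sin(\xi r)\dd r>0$.
\end{itemize}

We work with densities whose occupation numbers $p(x)/x^\alpha$ are bounded near the origin. Let $\caX$ be the Banach space of measurable functions, defined everywhere on $(0,1]$ and almost everywhere on $(1,\infty)$, with
\[
\|p\|_\caX=\|p\|_{L^1}+\sup_{0<x\le1}|p(x)|/x^\alpha<\infty .
\]
The first proposition defines the blow-up time and shows that our theorems apply to a large set of initial conditions. Its proof is given in the appendix.

\begin{proposition}\label{existence}
Let $0\le p_0\in\caX$ have mass $M=\int p_0$.\\
(i) Equation \eqref{main} has a unique maximal solution $p\in C^1([0,T),\caX)$. It is nonnegative and has constant mass. If $T<\infty$, then $\|p_t\|_\caX$ is unbounded.\\
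(ii) We have $T<\infty$ if $M>M_{\rm c}:=\int_0^\infty x^\alpha(\e{x}-1)^{-1}\dd x$. For any $M>0$ there is also a constant $C_M$ such that $T<\infty$ whenever $\int_0^\eps p_0>C_M\eps^\alpha$ for some $\eps\le1$.
\end{proposition}

For a solution with $T<\infty$ we write
\[
L_t=\log\frac1{T-t}.
\]
Our first theorem says that the condensate appears at once, and identifies its scale.

\begin{theorem}\label{jump}
Assume (A1) and (A2), and let $(p_t)$ be any solution as above with $T<\infty$. Then \eqref{cond} holds with some $\rho>0$ and $q\in L^1$, and $p_t\to q$ pointwise on $(0,1]$ and in $L^1([\eps,\infty))$ for every $\eps>0$. Moreover, there is $D<\infty$ such that
\[
\lim_{t\uparrow T}\int_{\lambda_t/D}^{D\lambda_t}p_t(x)\dd x=\rho,\qquad\text{where }\lambda_t=\Big(\frac{T-t}{L_t}\Big)^{1/\alpha}.
\]
\end{theorem}

The second theorem is our main result.

\begin{theorem}\label{shape}
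In the situation of Theorem~\ref{jump}, assume also (A3) and (A4). Then there are points $x_t$ with
\begin{equation}\label{position}
x_t\sim\Big(\alpha\kappa\rho\,\frac{T-t}{L_t}\Big)^{1/\alpha}\qquad\text{as }t\uparrow T,
\end{equation}
such that, uniformly for $z$ in compact subsets of $\bbR$,
\begin{equation}\label{gauss}
\lim_{t\uparrow T}\ \frac{x_t}{\sqrt{L_t}}\;p_t\Big(x_t+\frac{x_t}{\sqrt{L_t}}\,z\Big)=\rho\,\sqrt{\frac{\gamma}{2\pi}}\;\e{-\gamma z^2/2}.
\end{equation}
The bulk density satisfies
\begin{equation}\label{wake}
q(x)=x^{-1+\alpha\kappa_-/\kappa+o(1)}\qquad\text{as }x\downarrow0 .
\end{equation}
\end{theorem}

The right hand side of \eqref{gauss} has integral $\rho$, so the Gaussian line carries the whole condensate. The initial condition enters the limits only through the two numbers $T$ and $\rho$. In contrast to the case $T=\infty$, its behaviour near the origin has no influence on the shape. By Proposition~\ref{existence}(ii), $\rho$ need not be the excess mass $M-M_{\rm c}$.

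According to \eqref{wake}, the occupation numbers at time $T$ behave like $x^{-\nu}$ with
\[
\nu=1+\alpha(1-\kappa_-/\kappa).
\]
This is steeper than the equilibrium law $x^{-1}$. The exponent is anomalous, in that it depends on the whole function $w_0$ and not only on its homogeneity.

The following heuristic explains the constants. In the variable $s=\log(1/x)$, a line of mass $\rho$ at position $s$ amplifies the density at $s+r$ at rate $\rho\e{\alpha s}k(r)$. If the line moves with speed $\dot s$, a point in its path is amplified by the factor $\exp(\kappa\rho\e{\alpha s}/\dot s)$ before the line arrives. Spontaneous scattering provides a seed of mass about $\e{-\alpha s}$, which must be amplified to order one. Hence $\dot s\approx\kappa\rho\e{\alpha s}/(\alpha s)$, which leads to \eqref{position}. The work lies in showing that such a line always forms, that it keeps its mass, and that it moves continuously rather than by hopping. Condition (A4) is used only for the last point.

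\section{Example: photons in contact with a bath of electrons}

Consider isotropic radiation that is Compton scattered by electrons in thermal equilibrium. Let $\theta>0$ be the electron temperature in units of the electron rest energy. The photon spectrum solves \eqref{main} with $\alpha=2$ and the following kernel; see \cite{NP94}. Let $\sfk=\theta y(1,{\bf e})$ and $\sfk'=\theta x(1,{\bf e}')$ be the four-momenta of the photon before and after scattering, where the unit vectors satisfy ${\bf e}\cdot{\bf e}'=1-2z^2$. Let $\sfp,\sfp'$ be those of the electron, on the unit mass shell. With the Minkowski products $A=\sfp\cdot\sfk$ and $A'=\sfp\cdot\sfk'$,
\begin{equation}\label{KN}
w(x,y)=\frac{c}{xy}\int_0^1z\dd z\iint\delta(\sfp+\sfk-\sfp'-\sfk')\,F\,\e{-\sfp^0/\theta}\,\frac{{\rm d}^3\sfp}{\sfp^0}\frac{{\rm d}^3\sfp'}{\sfp'^0},
\end{equation}
where $F$ is the Klein--Nishina factor
\[
F=\frac A{A'}+\frac{A'}A+2\Big(\frac1A-\frac1{A'}\Big)+\Big(\frac1A-\frac1{A'}\Big)^2 .
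\]
The constant $c>0$ only fixes the unit of time.

\begin{proposition}\label{compton}
The kernel \eqref{KN} satisfies (A1), (A2) and (A3) for every $\theta>0$. There is $\theta_0>0$ such that it satisfies (A4) for all $\theta\le\theta_0$.
\end{proposition}

Thus Theorem~\ref{jump} holds for photons at every temperature, and Theorem~\ref{shape} holds at every fixed temperature below $\theta_0$. Small $\theta$ is the regime in which the Kompaneets equation is normally used. We have not computed a value for $\theta_0$.

\begin{proof}
\emph{Step 1: a formula for $w$.} Put
\[
Q=\sfk\cdot\sfk'=2\theta^2xyz^2,\qquad m=\sqrt{1+Q/2},\qquad \zeta=\frac{|x-y|}{2\sqrt{\theta xy}},
\]
as well as $v=\zeta/z$ and $\Gamma=\sqrt{1+\theta v^2}$. The mass shell conditions give $A-A'=Q$, and say that $(\sfp+\sfp')/2m$ is a future directed unit vector orthogonal to $\sfk-\sfk'$. These vectors form a hyperbolic plane, on which the phase space measure in \eqref{KN} is $m/\sqrt{2Q}$ times the area. The projection of $(1,0,0,0)$ onto $(\sfk-\sfk')^\perp$ has length $\Gamma$. We use geodesic polar coordinates $(\eta,\phi)$ around its direction, with $\phi=0$ pointing towards $\sfk+\sfk'$. Then
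\[
\sfp^0=m\Gamma\cosh\eta-\theta(y-x)/2,
\]
and the hyperbolic law of cosines gives $A+A'=m\sqrt{2Q}\,E/z$, where
\[
E=\frac{\sqrt{1+\theta v^2z^2}\,\cosh\eta-\sqrt{1-z^2}\,\sinh\eta\cos\phi}{\Gamma}\ \ge\ \max\{z,\e{-\eta}/\Gamma\}.
\]
Consequently
\[
F=1+(1-2Z)^2+2QZ,\qquad Z:=\frac{Q}{2AA'}=\frac{z^2}{z^2+m^2(E^2-z^2)}\in(0,1].
\]
Substitute $\cosh\eta=1+\theta b/(m\Gamma)$, and let $\langle\cdot\rangle$ be the average with respect to $\e{-b}\dd b\dd\phi/2\pi$. For a suitable choice of $c$ we obtain
\begin{equation}\label{S}
w(x,y)=\frac{\e{(y-x)/2}}{(xy)^{3/2}}\,S_\theta(\zeta,xy),\qquad S_\theta(\zeta,\lambda)=\int_0^1\Gamma^{-1}\e{-(m\Gamma-1)/\theta}\langle F\rangle\dd z,
\end{equation}
where the integrand is regarded as a function of $v$, $z$ and $\lambda=xy$.

\emph{Step 2: (A1).} Positivity, continuity and detailed balance can be read off from \eqref{S}. The scattering rate $\ell$ is a multiple of the thermal average of the total Klein--Nishina cross section times the relative velocity $A/(\sfp^0\sfk^0)\le2$. It is bounded because this cross section never exceeds Thomson's.

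Let $x\le y$. Since $A\ge Q$ and $A'\ge\theta x/(2\sfp^0)$, we have $F\le2+Q/A'\le2+4\theta y\sfp^0$. Moreover
\[
\theta y/(2\sfp^0)\le A=A'+Q\le2\theta x\sfp^0+2\theta^2xy,
\]
which forces $(\sfp^0)^2\ge\bar y/(4(1+\theta)x)$. As $\int_0^1\Gamma^{-1}\dd z=\sqrt{x/y}$, it follows that
\[
w(x,y)\le C x^{-1}\bar y^{-2}\exp\big(-c'\sqrt{\bar y/x}\big)
\]
with $c'>0$. This proves (A1).

\emph{Step 3: (A2) and (A3).} Let $\lambda\in[0,1]$. Both $F-2$ and $(m-1)/\theta$ contain a factor $z^2$, so the integrand of $S_\theta$ equals
\[
g(v)+z^2g_1(v,z,\lambda),\qquad g(v)=2\Gamma^{-1}\e{-(\Gamma-1)/\theta}.
\]
The denominator of $Z$ is at least $E^2$, and $1/E\le2\Gamma(1+\theta b)$. Also $(\Gamma-1)/\theta=v^2/(1+\Gamma)$. Hence $g$, $g'(v)/v$, $g_1$ and each of their derivatives in $(v,\lambda)$ are bounded by $C(1+v)^C\e{-(\Gamma-1)/\theta}$, uniformly in $z$, $\lambda$ and bounded $\theta$. They converge pointwise as $\theta\downarrow0$, when $\Gamma,m,E\to1$ and $Z\to z^2$. An integration by parts gives
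\begin{equation}\label{Ssplit}
S_\theta(\zeta,\lambda)=g(\zeta)+\zeta\int_\zeta^\infty\frac{g'(v)}v\dd v+\int_0^1z^2g_1(\zeta/z,z,\lambda)\dd z .
\end{equation}
Therefore $S_\theta\in C^2([0,\infty)\times[0,1])$, its derivatives of order at most two are $O(\e{-c'\zeta})$, and $\partial_\zeta^3S_\theta=O((1+|\log\zeta|)\e{-c'\zeta})$, uniformly for bounded $\theta$. This gives (A2) with $w_0=(xy)^{-3/2}S_\theta(\zeta,0)$, the convergence in (A3), and the bound in (A3) for $\zeta\le1$.

For $\zeta\ge1$, the derivatives of $S_\theta$ of order at most two are bounded by
\[
C\zeta\int_\zeta^\infty v^Cg(v)\dd v\le C'\zeta^{C'}g(\zeta).
\]
If $x,y\le1$, then $\lambda z\Gamma\le\sqrt{xy}\,(x+y)/2\le1$, so that $(m-1)\Gamma\le\theta^2$. Together with $F\ge1$ this yields $S_\theta\ge c'\zeta\int_\zeta^{\zeta+1}v^{-2}g(v)\dd v\ge c''g(\zeta)/\zeta$. The bound in (A3) follows.

\emph{Step 4: (A4).} We have $k(r)=2\e{r}\sinh(r/2)S_\theta(\zeta,0)$ for $r>0$. Thus $k(2\sqrt\theta\,r)=2\sqrt\theta\,k_\theta(r)$, where
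\[
k_\theta(r)=\e{2\sqrt\theta\,r}\,\zeta\,S_\theta(\zeta,0),\qquad\zeta=\sinh(\sqrt\theta\,r)/\sqrt\theta .
\]
By Step 3, as $\theta\downarrow0$, the function $k_\theta$ and its first three derivatives are dominated by $C\e{-c'r}$ and converge pointwise on $(0,\infty)$ to those of
\[
k_0(r)=r\int_0^1\big(1+(1-2z^2)^2\big)\,\e{-r^2/2z^2}\dd z .
\]
For this mixture of Gaussians,
\[
\int_0^\infty k_0(r)\sin(\xi r)\dd r\ge\sqrt{\pi/2}\int_0^1\xi z^3\e{-\xi^2z^2/2}\dd z\ge c'\min\{\xi,\xi^{-3}\}.
\]
The difference $d=k_\theta-k_0$ vanishes at zero, so that $\int d(r)\sin(\xi r)\dd r=\xi^{-3}\int d'''(r)(1-\cos\xi r)\dd r$. Hence
\[
\Big|\int_0^\infty d(r)\sin(\xi r)\dd r\Big|\le\min\Big\{\xi\int_0^\infty r|d(r)|\dd r,\ \frac2{\xi^3}\int_0^\infty|d'''(r)|\dd r\Big\}.
\]
Both integrals on the right tend to zero with $\theta$, and (A4) follows.
\end{proof}

From the formula for $k_0$ we get $k_0'(0)=\frac{22}{15}$, $\int k_0=\frac{46}{105}$ and $\int rk_0=\frac13\sqrt{\pi/2}$. The variance of the line and the exponent of the final spectrum therefore satisfy
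\[
\frac1\gamma\sim\frac{92}{77}\,\theta,\qquad \nu-1\sim\frac{70}{23}\sqrt{2\pi\theta}\qquad\text{as }\theta\downarrow0 .
\]

\section{Proof of the theorems}

We use the variables $s=\log(1/x)$ and $s'=\log(1/y)$, in which the condensation point is $s=+\infty$. Define
\[
n_t(s)=xp_t(x),\qquad u_t(s)=\e{\alpha s_+}n_t(s),\qquad m_t(s)=\int_s^\infty n_t(s')\dd s' ,
\]
so that $n_t$ is the mass density and $m_t(s)$ is the mass below energy $\e{-s}$. We also set
\[
K(s,s')=\bar y^\alpha a(x,y),\qquad G(s,s')=x\,\bar y^\alpha w(x,y).
\]
We identify densities with measures and write $K\mu(s)=\int K(s,s')\mu({\rm d}s')$. For $s\ge0$, equation \eqref{main} becomes
\begin{equation}\label{ueq}
\partial_tu_t=(Ku_t-\ell)\,u_t+Gu_t ,
\end{equation}
and $u_t(s)\le\|p_t\|_\caX\,\e{-s}$. The central object of the proof is the measure
\[
\tau_{t_1,t_2}({\rm d}s)=\Big(\int_{t_1}^{t_2}u_t(s)\dd t\Big)\dd s,\qquad\tau_t=\tau_{0,t},
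\]
which we call the \emph{activity}. Variation of constants gives, for $s\ge0$,
\begin{equation}\label{duhamel}
u_t(s)=\e{K\tau_t(s)}\Big(\e{-\ell t}u_0(s)+\int_0^t\e{-\ell(t-t')-K\tau_{t'}(s)}\,Gu_{t'}(s)\dd t'\Big).
\end{equation}
In particular $u_t(s)>0$ for $t>0$, unless $M=0$.

Since $a(x,y)=w(x,y)(1-\e{x-y})$, the kernel $K$ has the sign of $s-s'$. We write $K_\pm$ and $k_\pm$ for positive and negative parts. By (A1), for every $N$,
\begin{equation}\label{decay}
|K(s,s')|+G(s,s')\le C_N\e{-N|s-s'_+|}\qquad(s\ge0,\ s'\in\bbR),
\end{equation}
and by (A2), $K(h+s,h+s')\to k(s-s')$ locally uniformly as $h\to\infty$. For a positive measure $\mu$ put
\[
|\mu|_s=\sup_{s'\ge s}\mu([s',s'+1]),\qquad\|\mu\|=|\mu|_0+\mu((-\infty,0]).
\]
Then \eqref{decay} gives a constant $C_0$ with
\begin{equation}\label{local}
(|K|+G)\mu(s)\le C_0\big(|\mu|_{s_0}+\e{s_0-s}\|\mu\|\big)\qquad(s\ge s_0\ge0).
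\end{equation}
For $0<\eps\le1$ let $K^\eps=\min\{K,G/\eps\}$. From \eqref{ueq} we get, for $s\ge0$,
\begin{equation}\label{logs}
\partial_t\log(1+u_t)\le(|K|+G)u_t,\qquad\partial_t\log(\eps+u_t)\ge K^\eps u_t-\bar\ell .
\end{equation}
As $K\le\e{s-s'_+}G$, we have $K^\eps=K$ unless $\e{s-s'_+}>1/\eps$. Hence, for every $N$,
\begin{equation}\label{Keps}
0\le K-K^\eps\le C_N\,\eps\,\e{-N|s-s'_+|}.
\end{equation}

We begin with two a priori estimates. Both are also valid when $T=\infty$.

\begin{lemma}\label{activity}
There is $C$, depending only on the equation and on $M$, such that for $0\le t_1<t_2<T$,
\[
\|\tau_{t_1,t_2}\|\le C\Big(1+t_2-t_1+\log_+\frac1{T-t_2}\Big).
\]
\end{lemma}

\begin{proof}
Fix $s_0\ge0$, and let $\omega$ be the probability density on $[0,\infty)$ proportional to $\e{-\eps|s-s_0|}$. All constants below are independent of $s_0$. For $s,s'\ge0$ we have $|\omega(s)/\omega(s')-1|\le\eps\e{|s-s'|}$. By \eqref{decay} and \eqref{Keps},
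\[
\int_0^\infty\omega(s)K^\eps(s,s')\dd s\ge\omega(s')\Big(\int_0^\infty K(s,s')\dd s-C\eps\Big)\qquad(s'\ge0).
\]
The integral on the right tends to $\kappa-\kappa_->0$ as $s'\to\infty$. We can thus fix $\eps$, $c_0>0$ and $s_*\geq0$ so that the left hand side is at least $c_0\omega(s')$ for $s'\ge s_*$. For $s'<s_*$ it is bounded, and $\int_{-\infty}^{s_*}u_t\le\e{\alpha s_*}M$. Put
\[
Y(t)=\int\omega\log(\eps+u_t),\qquad Z(t)=\int\omega\,(\eps+u_t).
\]
Then \eqref{logs} gives $Y'\ge c_0Z-C$, and Jensen's inequality gives $Z\ge\e{Y}$.

If $c_0\e{Y(t)}\ge2C$, then $Y'\ge c_0\e{Y}/2$ from time $t$ on. As $Y$ is finite on $[0,T)$, this implies $T-t\le2\e{-Y(t)}/c_0$. In all cases, therefore,
\[
\log\eps\le Y(t)\le C'+\log_+\frac1{T-t}.
\]
Now integrate $c_0Z\le Y'+C$ over $[t_1,t_2]$, and use $Z(t)\ge c\int_{s_0}^{s_0+1}u_t$ and $\int_{-\infty}^0u_t\le M$.
\end{proof}

The quadratic part of the equation moves mass only towards larger $s$. Indeed, by the antisymmetry of $a$,
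\begin{equation}\label{flux}
\partial_tm_t(s)\ge J_t(s)-\bar\ell\,m_t(s),\qquad J_t(s)=\iint\limits_{s_1<s<s_2}|K(s_1,s_2)|\,n_t(s_1)u_t(s_2)\dd s_1\dd s_2 .
\end{equation}
Hence $\tilde m_t(s):=\e{\bar\ell t}m_t(s)$ is nondecreasing in $t$. The second estimate says that a region of large activity attracts almost all the mass lying shortly behind it.

\begin{lemma}\label{capture}
For every $D$ there is $c_D>0$ with the following property. If $0\le s_1<s_2$ and $I\subset[s_2+1,s_1+D]$ is an interval, then for $t_1<t_2<T$,
\[
\tilde m_{t_2}(s_2)\ge\big(1-\e{-c_D\tau_{t_1,t_2}(I)}\big)\,\tilde m_{t_1}(s_1).
\]
\end{lemma}

\begin{proof}
By continuity and (A2), $|K(s,s')|\ge c_D>0$ whenever $s\ge0$ and $1\le s'-s\le D$. So \eqref{flux} gives, for $t\ge t_1$,
\[
\partial_t\tilde m_t(s_2)\ge c_Du_t(I)\big(\tilde m_t(s_1)-\tilde m_t(s_2)\big)\ge c_Du_t(I)\big(\tilde m_{t_1}(s_1)-\tilde m_t(s_2)\big).
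\]
Integrating this linear inequality proves the claim.
\end{proof}

From now on $T<\infty$, so that $M>0$, and the constants $c,C>0$ may depend on the solution. By starting at a later time we may assume that $L_t\ge1$ on $[0,T)$. Lemma~\ref{activity} then gives
\begin{equation}\label{tauL}
\|\tau_t\|\le C_1L_t .
\end{equation}
On the other hand, $\|\tau_T\|=\infty$. Otherwise \eqref{local} and \eqref{logs} would bound $u_t$, and hence $Ku_t$, on $[0,T)\times[0,\infty)$. Then $f_t=p_t/x^\alpha$ would satisfy $\partial_tf_t\le C\|p_t\|_\caX$ on $(0,1]$ by \eqref{Xbound}, and Gronwall's lemma would bound $\|p_t\|_\caX$.

Define
\[
\sigma_t=\log(1/\lambda_t)=(L_t+\log L_t)/\alpha .
\]
The next proposition shows that a fixed positive mass travels along with $\sigma_t$.

\begin{proposition}\label{front}
There are $\rho>0$ and constants $D_0,C_2$ such that, as $t\uparrow T$,
\begin{equation}\label{window}
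m_t(\sigma_t-D)\to\rho\quad\text{for every }D\ge D_0,\qquad m_t(\sigma_t+D_0)\to0,
\end{equation}
and such that, for $t$ close to $T$,
\begin{equation}\label{ahead}
|\tau_t|_{\sigma_t+D_0}\le C_2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta=1/(4C_0)$ and choose $R\ge1$ with $C_0C_1\e{-R}\le1/4$. For integers $j\ge1$ put
\[
t_j=\inf\big\{t<T:\ |\tau_t|_{jR}\ge\delta L_t\big\},
\]
with $t_j=T$ if the set is empty. By \eqref{local}, \eqref{logs} and \eqref{tauL},
\begin{equation}\label{quiet}
u_t(s)\le C\e{L_t/2}=C(T-t)^{-1/2}\qquad\text{for }t<t_j,\ s\ge(j+1)R .
\end{equation}
The right hand side is integrable in time, so
\begin{equation}\label{quiet2}
|\tau_{t_j}|_{(j+1)R}\le C_2
\end{equation}
with $C_2$ independent of $j$. Since $\tau_T((-\infty,s])\le TM\e{\alpha s}$ for $s\geq0$, while $\|\tau_T\|=\infty$, it follows that $t_j<T$. The bound $u_t(s)\le\|p_t\|_\caX\,\e{-s}$ shows that $t_j\uparrow T$.

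Abbreviate $L_j=L_{t_j}$ and $I_j=[jR,(j+1)R+1]$. By continuity $|\tau_{t_j}|_{jR}=\delta L_j$. For large $j$, \eqref{quiet2} therefore gives $\tau_{t_j}(I_j)\ge\delta L_j$. Applied to $j-1$, it gives $\tau_{t_{j-1}}(I_j)\le(R+2)C_2$. Thus
\begin{equation}\label{cost}
\tau_{t_{j-1},t_j}(I_j)\ge\delta L_j/2\qquad\text{for large }j .
\end{equation}
Let $\mu_j=\tilde m_{t_j}(jR-1)>0$. Lemma~\ref{capture} and \eqref{cost} yield
\begin{equation}\label{recursion}
\mu_j\ge(1-\e{-cL_j})\,\mu_{j-1}\qquad\text{for large }j .
\end{equation}
Since $L_j\to\infty$, we obtain at first that $\mu_j\ge\e{-o(j)}$.

To improve this, let $t'=(t_j+T)/2$. By the monotonicity of $\tilde m$ and \eqref{tauL},
\[
c\,\mu_j(T-t_j)\le\int_{t_j}^{t'}m_t(jR-1)\dd t\le\int_{jR-1}^\infty\e{-\alpha s}\tau_{t'}({\rm d}s)\le C\e{-\alpha jR}L_j ,
\]
that is,
\begin{equation}\label{speed}
\mu_j\le C\e{\alpha(\sigma_{t_j}-jR)} .
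\end{equation}
Hence $L_j\ge cj$ for large $j$, and the losses in \eqref{recursion} are summable. The bounded sequence $\mu_j$ therefore converges to a strictly positive limit, and we can define
\[
\rho=\lim_{j\to\infty}m_{t_j}(jR-1)>0 .
\]

Now \eqref{speed} gives $\sigma_{t_j}\ge jR-C$. Conversely, \eqref{cost} for $j+1$ gives $\delta L_j/2\le CM\e{\alpha jR}(T-t_j)$, which means that $\sigma_{t_j}\le jR+C$. So there is $D_0$ such that, for large $j$ and $t\in[t_j,t_{j+1})$,
\[
\sigma_t-D_0\le jR-1,\qquad(j+2)R\le\sigma_t+D_0 .
\]
For such $t$, \eqref{ahead} follows from \eqref{quiet2}, and \eqref{quiet} gives $m_t(\sigma_t+D_0)\le C\e{L_t/2-\alpha\sigma_t}\to0$. For fixed $D\ge D_0$, monotonicity and Lemma~\ref{capture} with $I=I_{j+2}$ give
\[
\mu_j\le\tilde m_t(\sigma_t-D)\le(1+o(1))\,\mu_{j+2}.
\]
This completes the proof of \eqref{window}.
\end{proof}

It is convenient to use $\sigma$ as the time variable. Let $t(\sigma)$ be the inverse of $t\mapsto\sigma_t$, extended by $t(\sigma)=0$ for $\sigma\le\sigma_0$ and $t(\infty)=T$. For $t=t(\sigma)>0$ we have
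\begin{equation}\label{clock}
u_t(s)\dd t=\Lambda(\sigma)\,\e{\alpha(s_+-\sigma)}n_t(s)\dd\sigma,\qquad\Lambda(\sigma)=\frac{\alpha L_t}{1+1/L_t}\sim\alpha^2\sigma .
\end{equation}
Splitting the time interval at $t(h)$, and using \eqref{tauL} before and the mass bound after this time, we find for large $h$ that
\begin{equation}\label{tails}
\int\e{-\alpha|h-s_+|}\,\tau_T({\rm d}s)\le C\|\tau_{t(h)}\|+M\e{\alpha h}(T-t(h))\le Ch .
\end{equation}
In particular $G\tau_T(h)\le Ch$.

\begin{proof}[Proof of Theorem~\ref{jump}]
For $x\ge\eps$, the functions $\bsB[p_t](x)$ and $\bsC[p_t](x)$ are bounded in terms of $\eps$ and $M$ by (A1), and $\int x^\alpha\bsC[p_t](x)\dd x\le\bar\ell M$. Hence $p_t$ converges to some $q\in L^1$ in the two senses stated. In view of \eqref{window}, it remains to show that no further mass reaches the origin behind the mass $\rho$.

For a large integer $i$ put $t'=t(i+D_0+1)$ and $t''=t(i+D_0+2)$. By \eqref{clock},
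\[
\tau_{t',T}((-\infty,i])=\int_{D_0+1}^\infty\Lambda(i+\vt)\,\e{-\alpha\vt}\Big(\int_{-\infty}^i\e{\alpha(s_+-i)}n_{t(i+\vt)}(s)\dd s\Big)\dd\vt .
\]
The inner integral is at most $M$, and by \eqref{window} it tends to zero as $i\to\infty$ for fixed $\vt$. So the whole expression is $o(i)$, and $K_+\tau_{t',T}(s)=o(i)$ uniformly for $s\in[i-1,i]$.

During $[t',t'']$, a mass of at least $\rho/2$ lies in $[i+1,i+2D_0+2]$. Therefore $K_-\tau_{t',t''}(s)\ge ci$ for the same $s$. Solving \eqref{ueq} from time $t'$ on, we get
\[
u_t(s)\le\e{o(i)}\big(\e{-ci}u_{t'}(s)+Ci\big)\qquad\text{for }t\ge t'',\ s\in[i-1,i].
\]
With a smaller $c$, this shows that $\int_{i-1}^in_t\le\e{-ci}$ whenever $i$ is large and $\sigma_t\ge i+D_0+2$. Summing and using \eqref{window}, we obtain for large $i$
\[
\rho\le\lim_{t\uparrow T}m_t(i)\le\rho+\sum_{i'>i}\e{-ci'} .
\]
Letting $i\to\infty$ proves \eqref{cond}.
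\end{proof}

For the rest of this section we assume (A3) and (A4). By (A3), for distinct $s,s'\ge0$,
\begin{equation}\label{derivatives}
|\partial_sG|+|K|+|\partial_sK|+|\partial_s^2K|\le C\e{C|s-s'|}\,G .
\end{equation}
The kernel $K$ is continuously differentiable in $s$ across the diagonal, because the factor $1-\e{x-y}$ vanishes there. For $j\le2$ we have $\partial_s^jK(h+s,h+s')\to k^{(j)}(s-s')$ locally uniformly off the diagonal. The function $k$ is $C^1$ on $\bbR$ and $C^2$ away from zero, $k'(0)=w_0(1,1)$, and $k,k',k''$ are $O(\e{-|r|})$.

The following rigidity statement is the reason for universality.

\begin{lemma}\label{rigidity}
Let $\pi$ be a positive measure on $\bbR$ with $\sup_s\pi([s,s+1])<\infty$, whose support is unbounded above and below. Suppose that $H=k_+*\pi$ satisfies $H\le1$ on $\bbR$ and $H=1$ on the support of $\pi$. Then $\pi({\rm d}s)=\kappa^{-1}{\rm d}s$.
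\end{lemma}

\begin{proof}
In the sense of distributions, $H''$ equals $k'(0)\pi$ plus a bounded function. For $s$ in the support and $\eta>0$ we thus have
\[
0\ge H(s+\eta)+H(s-\eta)-2H(s)\ge k'(0)\,\tfrac\eta2\,\pi\big([s-\tfrac\eta2,s+\tfrac\eta2]\big)-C\eta^2 .
\]
So $\pi$ has a bounded density, which we also call $\pi$. Then $H\in C^1$, and $\pi H'=0$ almost everywhere because $H$ is maximal on the support.

Put $\phi=\pi-1/\kappa$, so that $H-1=k_+*\phi$ and $H'=k_+'*\phi$. Let $I=[s_1,s_2]$ have both endpoints in the support. Then $\int_I\phi H'=-\kappa^{-1}\int_IH'=0$. Writing $\phi_I=\phi1_I$, Plancherel's theorem turns this identity into
\begin{equation}\label{plancherel}
c\int_\bbR\psi(\xi)\,|\hat\phi_I(\xi)|^2\dd\xi=-\int_I\phi(s)\int_{-\infty}^{s_1}k'(s-s')\phi(s')\dd s'\dd s ,
\end{equation}
where $c>0$ is the normalisation constant and
\[
\psi(\xi)=\int_0^\infty k'(r)\cos(\xi r)\dd r=\xi\int_0^\infty k(r)\sin(\xi r)\dd r .
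\]
By (A4), $\psi(\xi)>0$ for $\xi\ne0$. The right hand side of \eqref{plancherel} is at most
\[
\mathcal E(s_1):=\|\phi\|_\infty\int_0^\infty\Big|\int_{-\infty}^0k'(s-s')\phi(s_1+s')\dd s'\Big|\dd s ,
\]
and here the inner integral is $O(\e{-s})$ uniformly in $s_1$.

Let $\chi$ be a Schwartz function with $\hat\chi\in C_c^\infty(\bbR\setminus\{0\})$. Then $\|\chi*\phi_I\|_2^2\le C_\chi\mathcal E(s_1)$. By Fatou's lemma,
\begin{equation}\label{fatou}
\|\chi*\phi\|_2^2\le C_\chi\liminf_{i\to\infty}\mathcal E(r_i)
\end{equation}
for every sequence $r_i\to-\infty$ in the support. In particular the Lipschitz function $\chi*\phi$ lies in $L^2$, and so it tends to zero at $-\infty$.

Choose the sequence so that $\phi(r_i+\cdot)$ has a weak-$*$ limit $\bar\phi$ in $L^\infty$. Then $\chi*\bar\phi=0$ for all such $\chi$, so the bounded function $\bar\phi$ is constant. From $0=H(r_i)-1\to\kappa\bar\phi$ we get $\bar\phi=0$. Dominated convergence now gives $\mathcal E(r_i)\to0$, and \eqref{fatou} shows that $\chi*\phi=0$ for all such $\chi$. Hence $\phi$ is constant, and it vanishes because $H=1$ somewhere.
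\end{proof}

We now look at the solution near position $h$ and time $t(h)$. Define
\[
\nu^h_\vt({\rm d}s)=n_{t(h+\vt)}(h+s)\dd s,\qquad\tau^h_\vt=\frac1{\alpha h}\,\tau_{t(h+\vt)}(h+\cdot),
\]
and
\[
\varphi(r)=\frac1\kappa\int_r^\infty k(r')\dd r' .
\]
The function $\varphi$ is strictly positive on $\bbR$ and has its only maximum at $\varphi(0)=1$. Moreover $\varphi''(0)=-\gamma$ and $\varphi(-\infty)=1-\kappa_-/\kappa$.

\begin{proposition}\label{limit}
Let $X(\vt)=\vt-\alpha^{-1}\log(\alpha\kappa\rho)$. As $h\to\infty$ we have, for every $\vt\in\bbR$,
\[
\nu^h_\vt\to\rho\,\delta_{X(\vt)},\qquad\tau^h_\vt\to\kappa^{-1}1_{\{s\le X(\vt)\}}\dd s\qquad\text{vaguely}.
\]
Uniformly in $\vt\in[-\infty,\infty]$ and for $s$ in compact sets,
\begin{equation}\label{phase}
\frac1{\alpha h}\,K\tau_{t(h+\vt)}(h+s)\to\varphi(s-X(\vt)).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to prove the claims along a subsequence of any given sequence $h\to\infty$. Until the last step, $X$ denotes an unknown function.

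\emph{Step 1: the mass sits at one point.} The function $\tilde m_{t(h+\vt)}(h+s)$ is bounded and monotone in both $\vt$ and $s$. By Helly's theorem we may assume that $\nu^h_\vt\to\nu_\vt$ vaguely for every $\vt$. By \eqref{window}, the limit has mass $\rho$ and is supported in $[\vt-D_0,\vt+D_0]$. It is stochastically nondecreasing in $\vt$.

By \eqref{flux}, $\int_0^TJ_t(h+s)\dd t$ is bounded in $h$. Rewrite this integral by means of \eqref{clock}. Since $\Lambda\to\infty$, Fatou's lemma gives
\[
\iint\limits_{s_1<s<s_2}|k(s_1-s_2)|\,\nu_\vt({\rm d}s_1)\,\nu_\vt({\rm d}s_2)=0
\]
for almost every $\vt$ and all rational $s$. Hence $\nu_\vt=\rho\delta_{X(\vt)}$ for almost every $\vt$, where $X$ is nondecreasing and $|X(\vt)-\vt|\le D_0$.

\emph{Step 2: the limit of the activity.} For every $\vt\le\infty$ we have, vaguely,
\begin{equation}\label{pi}
\tau^h_\vt\to\pi_\vt:=\alpha\rho\int_{-\infty}^\vt\e{\alpha(X(\vt')-\vt')}\,\delta_{X(\vt')}\dd\vt' .
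\end{equation}
Indeed, for a test function supported in $[-B,B]$, the times $\vt'\le-B-D_0-1$ contribute $O(1/h)$ by \eqref{ahead}. For the remaining times we use \eqref{clock} and dominated convergence, with majorant $C(1+|\vt'|)\e{-\alpha\vt'}$. Together with \eqref{decay} and \eqref{tails}, this gives
\begin{equation}\label{Kpm}
\frac1{\alpha h}\,K_\pm\tau_{t(h+\vt)}(h+s)\to k_\pm*\pi_\vt(s),
\end{equation}
locally uniformly in $s$. Both sides are monotone in $\vt\in[-\infty,\infty]$, and the limit is jointly continuous. The convergence is therefore uniform in $\vt$ as well.

\emph{Step 3: the constraint.} Let $t=t(h+\vt)$, and let $s$ lie in a compact set. From \eqref{duhamel} and \eqref{tails} we get
\begin{equation}\label{upper}
u_t(h+s)\le Ch\,\exp\big(K_+\tau_t(h+s)\big).
\end{equation}
From \eqref{logs}, \eqref{Keps} and \eqref{tails} we get, for every $\eps\in(0,1]$,
\begin{equation}\label{lower}
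\log\big(\eps+u_t(h+s)\big)\ge K\tau_t(h+s)-C\eps h+\log\eps-\bar\ell T .
\end{equation}
Recall that $n_t(h+s)=\e{-\alpha(h+s)}u_t(h+s)$. If $k*\pi_\vt$ exceeded $1$ at some point, then \eqref{lower} with small $\eps$ would make the mass near that point tend to infinity. If $\nu_\vt=\rho\delta_{X(\vt)}$ and $k_+*\pi_\vt(X(\vt))<1$, then \eqref{upper} would make the mass near $X(\vt)$ tend to zero. Both are impossible, so
\[
k*\pi_\vt\le1\quad\text{for all }\vt,\qquad k_+*\pi_\vt(X(\vt))\ge1\quad\text{for almost all }\vt .
\]

Put $\pi=\pi_\infty$ and $H=k_+*\pi$. Given $s$, take $\vt=\sup\{\vt':X(\vt')\le s\}$. Then $\pi_\vt$ is the restriction of $\pi$ to $(-\infty,s]$, so that $H(s)=k*\pi_\vt(s)\le1$. The second inequality shows that $H\ge1$ holds $\pi$-almost everywhere, and by continuity on the support of $\pi$. The other hypotheses of Lemma~\ref{rigidity} follow from $|X(\vt)-\vt|\le D_0$. Hence $\pi=\kappa^{-1}{\rm d}s$.

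\emph{Step 4: identification of $X$.} As $\pi$ has neither atoms nor gaps, $X$ is strictly increasing and continuous. By monotonicity, $\nu_\vt=\rho\delta_{X(\vt)}$ then holds for every $\vt$. Integrating $\e{-\alpha s}$ against $\pi$ over $(X(\vt),\infty)$ and using \eqref{pi}, we find
\[
\e{-\alpha X(\vt)}/(\alpha\kappa)=\rho\,\e{-\alpha\vt}.
\]
This is the claimed formula for $X$. The remaining claims follow from \eqref{pi} and \eqref{Kpm}.
\end{proof}

Proposition~\ref{limit} describes the exponential factor in \eqref{duhamel}. To obtain the shape on the scale $L_t^{-1/2}$, we also have to show that the second factor is nearly constant on that scale.

\begin{proof}[Proof of Theorem~\ref{shape}]
\emph{Step 1: the bulk.} Let $u_T(h)=\e{(\alpha-1)h}q(\e{-h})$ be the limit of $u_t(h)$. By \eqref{phase},
\[
K\tau_T(h)=\alpha h\,\varphi(-\infty)+o(h),\qquad\inf_{t\le T}K\tau_t(h)\ge-o(h).
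\]
Hence \eqref{duhamel} and \eqref{tails} give $\log u_T(h)\le\alpha h\varphi(-\infty)+o(h)$. Since $\varphi(-\infty)>0$, the matching lower bound follows from \eqref{lower} by letting $h\to\infty$ and then $\eps\downarrow0$. This proves \eqref{wake}.

\emph{Step 2: the exponential factor.} From now on let $t\uparrow T$, $h=\sigma_t$ and $L=L_t\sim\alpha h$. For $t'\le t$ put
\[
\Psi_{t'}(s)=\int_0^\infty K(s,s')\,\tau_{t'}({\rm d}s'),\qquad g_{t'}(s)=\int_0^\infty G(s,s')\,\tau_{t'}({\rm d}s').
\]
By \eqref{decay}, these differ from $K\tau_{t'}(s)$ and $G\tau_{t'}(s)$ by $O(\e{-s})$. The function $\Psi_t$ is $C^2$ because $\tau_t$ has a density. For $j\le2$ we have, locally uniformly in $s$,
\begin{equation}\label{C2}
L^{-1}\Psi_t^{(j)}(h+s)\to\varphi^{(j)}(s-X(0)).
\end{equation}
Indeed, $\partial_s^jK$ converges off the diagonal, and its tails are controlled by \eqref{decay}, \eqref{tauL} and \eqref{derivatives}. A neighbourhood of the diagonal of width $\eta$ contributes $O(\eta)$ in the limit, since $\partial_s^jK$ is bounded and the limit of $\tau^h_0$ has a bounded density.

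Choose $\eta\in(0,1)$ with $\varphi''\le-2\gamma/3$ on $[-\eta,\eta]$, and let
\[
W=[h+X(0)-\eta,\ h+X(0)+\eta].
\]
By \eqref{C2}, for $t$ close to $T$ we have $\Psi_t''\le-\gamma L/2$ on $W$. The maximum of $\Psi_t$ on $W$ is attained at an interior point $s_t=h+X(0)+o(1)$. Thus $x_t:=\e{-s_t}$ satisfies \eqref{position}. Moreover
\begin{equation}\label{parabola}
\Psi_t(s_t+z/\sqrt L)-\Psi_t(s_t)\to-\gamma z^2/2
\end{equation}
locally uniformly in $z$, and the left hand side is at most $-\gamma z^2/4$ as long as $s_t+z/\sqrt L\in W$.

\emph{Step 3: the second factor.} Let $\hat t=t(h+X(0)-D_0-2)$, which is less than $t$ because $X(0)\le D_0$. Let $s\in W$. By \eqref{phase} and the positivity of $\varphi$,
\begin{equation}\label{late}
\Psi_{t'}(s)\ge cL\qquad\text{for }\hat t\le t'\le t .
\end{equation}
For $t'\le\hat t$ we have $|\tau_{t'}|_{s-1}\le C_2$ by \eqref{ahead}. Since $K(s,s')\ge cG(s,s')$ for $0\le s'\le s-1$, it follows that
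\begin{equation}\label{early}
\Psi_{t'}(s)\ge c\,g_{t'}(s)-C\qquad\text{for }t'\le\hat t .
\end{equation}

Next we split the integrals over $s'$ at $|s-s'|=\eps\log L$. Here $\eps>0$ is fixed so small that, for large $L$, the factor $C\e{C|s-s'|}$ in \eqref{derivatives} is at most $\frac12L^{1/10}$ on the near part. By \eqref{decay} and \eqref{tauL}, the far part contributes less than any negative power of $L$. For $t'\le t$ and large $L$ we obtain
\begin{equation}\label{compare}
|\Psi_{t'}|+|\partial_s\Psi_{t'}|\le L^{1/10}g_{t'}+1,\qquad|\partial_s\partial_{t'}g_{t'}|\le L^{1/10}\partial_{t'}g_{t'}+R_{t'}
\end{equation}
on $W$, where $R_{t'}\ge0$ and $\int_0^tR_{t'}(s)\dd t'\le1$.

By (A1), (A2) and dominated convergence, $\ell(x)$ has a limit $\ell_0$ as $x\downarrow0$. Define
\[
P(s)=\int_0^{\hat t}\e{-\ell_0(t-t')-\Psi_{t'}(s)}\,\partial_{t'}g_{t'}(s)\dd t' .
\]
We have $g_{\hat t}(s)\ge1$ by \eqref{late} and \eqref{compare}. Taking $g=g_{t'}(s)$ as the variable of integration, \eqref{early} and \eqref{compare} give
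\begin{align*}
P(s)&\ge c\int_0^1\e{-L^{1/10}g}\dd g\ge cL^{-1/10},\\
|P'(s)|&\le CL^{1/10}\int_0^\infty(1+g)\,\e{-cg}\dd g+C\le CL^{1/10}.
\end{align*}
Therefore $|(\log P)'|\le CL^{1/5}=o(\sqrt L)$ on $W$.

Now compare $P(s)$ with the bracket in \eqref{duhamel}. The initial condition contributes $O(\e{-s})$, and so does the part of $Gu_{t'}$ coming from $s'<0$, by \eqref{late} and \eqref{early}. The times $t'\ge\hat t$ contribute $O(L\e{-cL})$ by \eqref{late}. All of these are negligible compared with $P(s)$. Hence, uniformly on $W$,
\[
n_t(s)=(1+o(1))\,\e{-\alpha s}P(s)\,\e{\Psi_t(s)} .
\]

\emph{Step 4: conclusion.} By \eqref{parabola} and Step 3,
\[
\frac{n_t(s_t+z/\sqrt L)}{n_t(s_t)}\to\e{-\gamma z^2/2}
\]
locally uniformly in $z$. The ratio is at most $C\e{|z|-\gamma z^2/4}$ as long as $s_t+z/\sqrt L\in W$. By Proposition~\ref{limit}, $\int_Wn_t\to\rho$. Dominated convergence thus gives $n_t(s_t)/\sqrt L\to\rho\sqrt{\gamma/2\pi}$. Returning to the variable $x=\e{-s}$, we obtain \eqref{gauss}.
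\end{proof}

\section{Appendix: proof of Proposition \ref{existence}}

(i) By (A1) with $N=1$, both $w(x,y)$ and $w(y,x)$ are at most $C\min\{\bar x,\bar y\}\max\{\bar x,\bar y\}^{-\alpha-2}$. Therefore
\begin{equation}\label{Xbound}
\sup_{x>0}\int_0^\infty\big(w(x,y)+w(y,x)\big)|p(y)|\dd y\le C\|p\|_\caX .
\end{equation}
Also $\|x^\alpha\bsC[p]\|_{L^1}\le\bar\ell\,\|p\|_{L^1}$. So the right hand side of \eqref{main} is the sum of a bounded linear and a bounded quadratic map on $\caX$. The Picard--Lindel\"of theorem gives existence, uniqueness and the blow-up alternative. The solution solves a linear equation with the bounded multiplier $\bsB[p_t]$ and the positive operator $x^\alpha\bsC$, and so it stays nonnegative. Mass is conserved by Fubini's theorem.

(ii) Suppose that $T=\infty$. Lemma~\ref{activity} and \eqref{flux}, which rely only on part (i), give
\begin{equation}\label{nozero}
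m_t(s)\le\e{\bar\ell}\int_t^{t+1}m_{t'}(s)\dd t'\le C_M\,\e{-\alpha s}\qquad(t,s\ge0).
\end{equation}
For $t=0$ this proves the second claim. It remains to show that $M\le M_{\rm c}$, for which we use a variant of the usual entropy argument; compare \cite{EM01}.

Put $\zeta_t(x)=\e{x}p_t(x)/(x^\alpha+p_t(x))\le\e{x}$. Then
\[
\partial_tp_t(x)=\int_0^\infty\Omega_t(x,y)\big(\zeta_t(y)-\zeta_t(x)\big)\dd y
\]
with the symmetric kernel $\Omega_t(x,y)=w(x,y)\e{-y}(x^\alpha+p_t(x))(y^\alpha+p_t(y))$. For a bounded, continuous, nondecreasing function $\chi\ge0$ let
\[
\mathcal F_\chi(p)=\int_0^\infty\int_0^{p(x)}\chi\Big(\frac{\e{x}v}{x^\alpha+v}\Big)\dd v\dd x\ \in\ [0,M\sup\chi].
\]
By \eqref{Xbound} we may symmetrise, and we find
\[
\frac{\rm d}{{\rm d}t}\mathcal F_\chi(p_t)=-\frac12\iint\Omega_t(x,y)\big(\zeta_t(x)-\zeta_t(y)\big)\big(\chi(\zeta_t(x))-\chi(\zeta_t(y))\big)\dd x\dd y\le0 .
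\]

First take $1_{[2Z,\infty)}\le\chi\le1_{[Z,\infty)}$ with $Z>1$. The argument of $\chi$ is at least $2Z$ if $\e{x}\ge4Z$ and $v\ge4Zx^\alpha\e{-x}$. So $\mathcal F_\chi(p_t)\le\mathcal F_\chi(p_0)$ implies
\[
\int_B^\infty p_t\le\int_{\log Z}^\infty p_0+4Z\int_B^\infty x^\alpha\e{-x}\dd x\qquad(B\ge\log4Z).
\]
Together with \eqref{nozero}, this shows that the family $(p_t)$ is tight on $(0,\infty)$.

Now take $\chi=\arctan$. The dissipation tends to zero along a sequence $t_i\to\infty$, and we may assume that $\int_1^2\zeta_{t_i}$ converges to some $z\ge0$. For every compact interval $I$ with $[1,2]\subset I\subset(0,\infty)$, the inequalities of Jensen and Cauchy--Schwarz give
\[
\int_I\big|(\e{x}-z)\,p_{t_i}(x)-zx^\alpha\big|\dd x=\int_I\big(x^\alpha+p_{t_i}(x)\big)\,|\zeta_{t_i}(x)-z|\dd x\to0 .
\]
As $p_{t_i}\ge0$ and $I$ may reach arbitrarily close to the origin, this forces $z\le1$. Hence $\int_Ip_{t_i}\to\int_Izx^\alpha(\e{x}-z)^{-1}\dd x\le M_{\rm c}$, and tightness gives $M\le M_{\rm c}$. \qed

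\end{document}
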